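# The information-theoretic threshold of the stochastic block model with many communities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp threshold for weak recovery in the symmetric stochastic block model when the number $K$ of communities tends to infinity, for every $K=o(n)$ and all edge probabilities. At fixed average degree $d$ and signal strength $\lambda>0$, weak recovery is possible if and only if $d\lambda>1$. Chin, Mossel, Sohn and Wein had placed this threshold between $1$ and $14$. For fixed large $K$, we determine the recovery and detection thresholds up to a factor $1+o_K(1)$, uniformly in $\lambda$. This asymptotically closes the gap between the bounds of Banks, Moore, Neeman and Netrapalli. We also find the optimal fraction of recovered labels, apart from exceptional parameter values.

## 1. Introduction

### 1.1 The problem

Each vertex $v\in[n]$ gets an independent uniform label $\sigma_v\in[K]$, where $K\ge3$. Given $\sigma$, pairs are joined independently, with probability $p$ if their labels agree and $q$ otherwise. Call the resulting graph $G$. Put
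$$s=\frac nK,\qquad r=\frac{p+(K-1)q}{K},\qquad d=nr,\qquad \lambda=\frac{p-q}{Kr},$$
so that $p/r=1+(K-1)\lambda$. Complementing $G$ if necessary, we assume $0<r\le 1/2$. Define
$$\operatorname{ov}(\sigma,\tau)=\max_{\pi\in S_K}\frac1n\#\{v:\sigma_v=\pi(\tau_v)\},\qquad \operatorname{opt}=\sup_{\hat\sigma}\mathbb E\operatorname{ov}(\sigma,\hat\sigma(G)).$$
The supremum is over all estimators, possibly randomized. *Weak recovery* means that $\operatorname{opt}-1/K$ stays bounded away from zero. We ask when it is possible for large $K$.

Throughout, $h(y)=y\log y-y+1$, and $e(S)$ is the number of edges inside $S$. "Whp" means with probability $1-o(1)$.

### 1.2 Previous results

**Fixed $K$, $d$ and $\lambda$.** Banks, Moore, Neeman and Netrapalli [BMNN] proved that weak recovery and detection are impossible for $d<d_{\rm low}$ and possible for $d>d_{\rm up}$, where
$$d_{\rm low}=\frac{2\log(K-1)}{(K-1)\lambda^2},\qquad d_{\rm up}=\frac{2K\log K}{h(1+(K-1)\lambda)+(K-1)h(1-\lambda)} .$$
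As $K\to\infty$, these bounds match for planted colouring, where $p=0$. Their ratio tends to $2$ when $K\lambda\to0$, and is unbounded when $K\lambda\to\infty$. Abbe and Sandon [AbS] obtained a similar upper bound, which is better at small degree.

For $\lambda<0$, a variational characterization of the threshold is known [CKPZ]. The threshold is $d\lambda^2=1$ for two communities [MNS, Ma], for $K=3,4$ at large degree [MSS], and, by a recent preprint, for $K=3$ at all degrees [O].

**Growing $K$.** For $d,\lambda$ of constant order and $1\ll K\ll n$, Chin, Mossel, Sohn and Wein [CMSW] proved that weak recovery is impossible if $d\lambda<1$ and possible if $d\lambda>14$. Zhang and Zhou [ZZ] proved that almost all labels can be recovered when $sI/\log K\to\infty$, where $I$ is the Rényi divergence of order $1/2$ between the two edge laws. Chen and Xu [CX] located the exact recovery threshold up to constant factors.

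### 1.3 Balanced loads

The answer involves the following notion of Hajek [H]. Let each edge of a finite graph split one unit of mass between its endpoints. The *load* $b_v$ is the mass received by $v$. The allocation is *balanced* if no edge gives positive mass to an endpoint whose load is strictly larger than that of its other endpoint. We use three known results.

* **(L1)** Balanced allocations exist and all give the same loads. Moreover $\max_v b_v=\max_S e(S)/|S|$ [H]. Adding edges does not decrease any load [D, Lemma 2.2].
* **(L2)** Let $mp_m\to a\in(0,\infty)$. In $G(m,p_m)$, the empirical load distribution converges weakly in probability to a deterministic law $\mu_a$. The maximal load converges in probability to $\rho(a)=\max\operatorname{supp}\mu_a$ [AnS, Theorems 1 and 3].
* **(L3)** $\rho=1$ on $(0,1]$, and $\rho$ is continuous and strictly increasing on $[1,\infty)$ [DD, Section 2.1].

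A fixed-point formula for $\mu_a$ is given in [AnS, Theorem 2]. Set $\mu_0=\delta_0$. For $\alpha\in(0,1]$, let $a_*(\alpha)$ be the unique $a\ge1$ with $\rho(a)=1/\alpha$. In particular $a_*(1)=1$.

### 1.4 New results

Put
$$Y=\max(e,\,p/r),\qquad \hat\alpha=\frac{\log Y}{\log K}\in(0,1],\qquad D=\mathrm{KL}(\mathrm{Ber}(p)\,\|\,\mathrm{Ber}(r)),\qquad \Gamma=\frac{sD}{2\log K}.$$

**Theorem 1.** Suppose $K\to\infty$, $s\to\infty$ and $\hat\alpha\to\alpha$.

**(a)** Let $\alpha=0$. Then $\operatorname{opt}\to0$ if $\limsup\Gamma<1$, and $\operatorname{opt}\to1$ if $\liminf\Gamma>1$.

**(b)** Let $\alpha>0$. If $sp\to a\in[0,\infty)$, then
$$\mu_a\big((1/\alpha,\infty)\big)\le\liminf\operatorname{opt}\le\limsup\operatorname{opt}\le\mu_a\big([1/\alpha,\infty)\big).$$
If $sp\to\infty$, then $\operatorname{opt}\to1$. In particular, weak recovery is impossible for $a<a_*(\alpha)$ and possible for $a>a_*(\alpha)$.

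The lower bounds on the overlap are attained whp, up to $o(1)$.

After passing to subsequences, this applies to all $p$ and $q$: sparse or dense, assortative or disassortative. For given $a$, the two bounds in (b) agree for all but countably many $\alpha$.

**Corollary.** Fix $d>0$ and $\lambda\in(0,1]$, and let $1\ll K\ll n$. Weak recovery is possible if and only if $d\lambda>1$.

Define $g(\alpha)=\alpha\,a_*(\alpha)/2$ for $\alpha>0$, and $g(0)=1$. We check in Section 2 that $g$ is continuous and that $g<1$ on $(0,1]$. Clearly $g(1)=1/2$.

**Theorem 2.** For every $\varepsilon\in(0,1)$ there are $K_0$ and $c>1/K_0$ with the following property. Fix $K\ge K_0$, $\lambda\in[-\frac1{K-1},1]\setminus\{0\}$ and $d>0$, and let $n\to\infty$. Put $d_*=g(\hat\alpha)\,d_{\rm up}$.

1. If $d\le(1-\varepsilon)d_*$, then $\operatorname{opt}\to1/K$, and the law of $G$ is contiguous to that of $G(n,d/n)$.
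2. If $d\ge(1+\varepsilon)d_*$, then $\liminf\operatorname{opt}\ge c$, and some test distinguishes $G$ from $G(n,d/n)$ with vanishing error.

Here "contiguous" means that events of vanishing probability for $G(n,d/n)$ have vanishing probability for $G$. Thus the first-moment bound $d_{\rm up}$ is asymptotically exact precisely when $\lambda\le K^{-1+o(1)}$, which includes the whole disassortative range.

Our estimators are not computationally efficient. When $1/\alpha$ is an atom of $\mu_a$, Theorem 1(b) only brackets the optimal overlap.

### 1.5 Method and credit

We start from the idea of Rohe, Qin and Fan [RQF]. With many small blocks, they pool all pairs outside the blocks into a single background probability. They then compare a fitted partition with the true one through a refinement, following [CWA].

We use a pooled likelihood $\Lambda$ in which each vertex either joins a block at a price of $\log K$ or stays in the background. Our main inequality, Proposition 7, says that the large cells in the common refinement of the truth and a posterior sample must account for all of $\Lambda$. Both directions of Theorem 1 follow from it.

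Densest subgraphs and balanced loads were used for matching correlated random graphs by Ding and Du [DD] and by Du [D]. Their results suggested the form of Theorem 1(b). The constant in Theorem 1(a) parallels the one for a single hidden community [HWX]. Truncated second moments were used for related Gaussian models in [BMVVX].

## 2. Preliminaries

### 2.1 Consequences of (L1)–(L3)

The map $a\mapsto\mu_a$ is weakly continuous, by (L2) and a diagonal argument. The law $\mu_a$ has mean $a/2$ and an atom at $0$, so $\rho(a)>a/2$.

By Chernoff's bound, a given set of $xm$ vertices of $G(m,a/m)$ spans at least $(1+\varepsilon)axm/2$ edges with probability at most $(x/e)^{c(\varepsilon)axm}$. A union bound gives $\rho(a)\sim a/2$ as $a\to\infty$. Since $g=a_*/(2\rho(a_*))$, the stated properties of $g$ follow. Also $a/2\le t+\rho(a)\mu_a((t,\infty))$, so
$$\mu_a((t,\infty))\to1\quad\text{as }a\to\infty,\text{ for each fixed }t>0.\tag{1}$$

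If $a\le1$, the limiting fraction of vertices in tree components of size at most $k$ tends to $1$ as $k\to\infty$. These vertices have load at most $1-1/k$. Hence $\mu_a([1,\infty))=0$ for $a\le1$. Together with (L2) and (L3), this gives the last sentence of Theorem 1(b) from the displayed bounds. It also gives the Corollary, where $\alpha=1$ and $a=d\lambda$.

### 2.2 Classes and cells

Let $V_i=\sigma^{-1}(i)$ and $n_i=|V_i|$. We have $\sum_i(n_i-s)^2=O_P(n)$. So when $s\to\infty$, Cauchy–Schwarz gives
$$\sum_i n_i^2=(1+o_P(1))ns,\qquad \sum_i n_i\,|n_i/s-1|=o_P(n).\tag{2}$$

A nonempty subset of some $V_i$ is called *monochromatic*. For a set of size $N$ we always write $x=N/s$. The expected number of monochromatic $N$-sets is at most
$$Ks^N/N!\le K(e/x)^N.\tag{3}$$

The *cells* of a labelling $\tau$ are the nonempty sets $V_i\cap\tau^{-1}(j)$. Write $N_{ij}=|V_i\cap\tau^{-1}(j)|$ and $w=n/K^2$.

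### 2.3 Likelihoods

Let $\mathbb Q$ be the law of $G(n,r)$. For a pair $uv$, let $\ell_{uv}=p/r$ if it is an edge, and $\ell_{uv}=(1-p)/(1-r)$ otherwise. Then $0\le\ell_{uv}\le Y\le K$. Put
$$W(S)=\sum_{\{u,v\}\subseteq S}\log\ell_{uv},\qquad z_{uv}(\tau)=K\mathbf 1\{\tau_u=\tau_v\}-1.$$
The likelihood ratio of a labelling $\tau$ against $\mathbb Q$, and that of the law of $G$, are
$$L(\tau)=\prod_{u<v}\Big(1+\frac{z_{uv}(\tau)(\ell_{uv}-1)}{K-1}\Big),\qquad Z=K^{-n}\sum_\tau L(\tau).$$
A *posterior sample* is drawn, given $G$, with probabilities $K^{-n}L(\tau)/Z$. The truth $\sigma$ and a posterior sample are i.i.d. given $G$.

For fixed $\tau$, the factors of $L(\tau)$ are independent given $\sigma$. The factor of $uv$ has conditional mean
$$1+\frac\kappa n z_{uv}(\sigma)z_{uv}(\tau),\qquad\text{where }\ \kappa=\frac{n\,\mathbb E_{\mathbb Q}(\ell-1)^2}{(K-1)^2}.\tag{4}$$

**Lemma 3.** Let $S$ be monochromatic of size $N$, and let $\theta\ge0$. Then
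$$\log\mathbb E[e^{\theta W(S)}\mid\sigma]\le\theta(1+\theta)Y^\theta\,x\,\Gamma N\log K.\tag{5}$$
Each summand of $W(S)$ has mean $D$ and second moment at most $4D\log Y$. Finally, $\kappa=O(\Gamma Y\log K/K)$.

*Proof.* Suppose $f(1)=f'(1)=0$ and $f''(y)\le C/y=Ch''(y)$ on $(0,Y]$. Then $f\le Ch$ on $[0,Y]$, so $\mathbb E_{\mathbb Q}f(\ell)\le CD$.

Taking $f(y)=y^{1+\theta}-1-(1+\theta)(y-1)$ gives
$$\mathbb E_{\mathbb Q}\ell^{1+\theta}\le1+\theta(1+\theta)Y^\theta D.$$
This proves (5), since $\binom N2D\le x\Gamma N\log K$. The case $\theta=1$ gives $\mathbb E_{\mathbb Q}(\ell-1)^2\le2YD$, hence the bound on $\kappa$. Taking $f(y)=y\log^2y$ gives the second moment. ∎

### 2.4 The pooled likelihood

Define
$$\Lambda=\max_{S_1,\dots,S_K}\sum_j\big(W(S_j)-|S_j|\log K\big)\ \ge 0,$$
where the sets $S_j\subseteq[n]$ are disjoint and may be empty. The sum $\sum_jW(S_j)$ is the log-likelihood ratio of the model with probability $p$ inside each $S_j$ and the pooled probability $r$ everywhere else.

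**Lemma 4.** Under $\mathbb Q$, whp $\Lambda\le n$. Under the block model, whp $\log Z\ge\Lambda-n$.

*Proof.* Summing over all families gives $\mathbb E_{\mathbb Q}e^\Lambda\le\sum K^{-\sum_j|S_j|}=2^n$. Therefore $\mathbb E[e^\Lambda/Z]\le2^n$ under the block model. Apply Markov's inequality to both bounds. ∎

## 3. Uniform bounds on monochromatic sets

In this section $s\ge1$, and $K$ may be fixed or growing.

**Lemma 5.** Fix $\varepsilon,\Gamma_0>0$. If $\Gamma\le\Gamma_0$ and $\hat\alpha$ is small enough in terms of $\varepsilon$ and $\Gamma_0$, then
$$X=\sum_{S\text{ monochromatic}}\Big(W(S)-\big(\Gamma|S|/s+\varepsilon\big)|S|\log K\Big)^+$$
satisfies $\mathbb EX\le C(\varepsilon,\Gamma_0)K\log K$.

*Proof.* Put $\varepsilon'=\varepsilon/(2\Gamma_0)$. For $|S|=N$, define $\theta$ by $Y^{2\theta}=1+\varepsilon'/x$. Since $1+\theta\le Y^\theta$, the right side of (5) is at most $\theta(\Gamma x+\varepsilon/2)N\log K$. Using $y^+\le e^{\theta y}/\theta$, the summand of $S$ has conditional mean at most
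$$\theta^{-1}e^{-\theta\varepsilon N(\log K)/2}=\theta^{-1}(1+\varepsilon'/x)^{-\varepsilon N/(4\hat\alpha)}.$$
If $\varepsilon/(4\hat\alpha)\ge\max(1,2e/\varepsilon')$, Bernoulli's inequality bounds this by $\theta^{-1}(2e/x)^{-N}$. Also $\theta^{-1}\le2(1+N/\varepsilon')\log K$. By (3),
$$\mathbb EX\le2K\log K\sum_{N\ge1}(1+N/\varepsilon')2^{-N}.\qquad∎$$

**Lemma 6.** Fix $\varepsilon,a_0>0$ and suppose $sp\le a_0$. For all small enough $\delta>0$,
$$X'=\sum_{S\text{ monochromatic},\ |S|\le\delta s}\big(e(S)-(1+\varepsilon)|S|+1\big)^+$$
satisfies $\mathbb EX'=O(K)$.

*Proof.* If $N\le2/\varepsilon$, the summand is bounded, and it vanishes unless $e(S)\ge N$. That event has probability $O(p^N)$, so these sets contribute $O(K)$ by (3).

If $N>2/\varepsilon$ and $x\le\delta\le1/e$, the summand is at most $(1/x)^{e(S)-(1+\varepsilon/2)N}$. Moreover
$$\mathbb E[(1/x)^{e(S)}\mid\sigma]\le e^{N^2p/(2x)}\le e^{a_0N/2}.$$
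By (3), these sets contribute at most $K\sum_N(e^{1+a_0/2}\delta^{\varepsilon/2})^N$, which is $O(K)$ for small $\delta$. ∎

## 4. The main inequality

Assume the hypotheses of Theorem 1, with $\Gamma$ bounded in case (a) and $a<\infty$ in case (b). Then $\Gamma$ and $\kappa$ are bounded in both cases. In case (a), this follows from Lemma 3. In case (b) we have $p>r$, so $D\le p\log K$ and $\mathbb E_{\mathbb Q}(\ell-1)^2\le2p^2/r\le2pK$.

Given $\delta>0$, call a cell *large* if it has more than $\delta s$ vertices, and *small* otherwise. Let $U$ be the union of the large cells.

**Proposition 7.** For every $\varepsilon>0$ there is $\delta\in(0,\varepsilon)$ such that the cells of a posterior sample whp satisfy
$$\sum_{S\text{ large}}\big(W(S)-|S|\log K\big)\ge\Lambda-\varepsilon n\log K.$$

*Proof.* **Step 1: truncation.** Put
$$\widetilde W(S)=\begin{cases}(|S|-1)\log K,&S\text{ large},\\ \min\{W(S),(|S|-1)\log K\},&S\text{ small}.\end{cases}$$
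We claim that, for large $K$, every monochromatic $N$-set satisfies
$$\mathbb E[e^{\widetilde W(S)}\mid\sigma]\le(e^{2\Gamma}\log K)^N(1+N/w)^{N-1}.\tag{6}$$

Note that $N/w=Kx$. If $x\log K\ge1$, which covers all large sets, then $e^{\widetilde W}\le K^{N-1}\le(Kx\log K)^{N-1}$, and (6) holds.

Otherwise, let $\theta$ be the largest number in $[0,1]$ with $Y^\theta x\log K\le1$. Then $e^{\widetilde W}\le e^{\theta W}K^{(1-\theta)(N-1)}$. By (5), $\mathbb E[e^{\theta W}\mid\sigma]\le e^{2\Gamma N}$. Since $Y\le K$, we also have $K^{1-\theta}\le\max(1,Kx\log K)$. This proves (6).

**Step 2: the truncated partition function.** Let $L^\circ(\tau)$ be the product of the factors of $L(\tau)$ over pairs not contained in a cell. Define
$$M=K^{-n}\sum_\tau L^\circ(\tau)\prod_{\text{cells }S}e^{\widetilde W(S)}.$$
Pairs not contained in a cell have $z_{uv}(\sigma)z_{uv}(\tau)\le1$. So $\mathbb E[L^\circ(\tau)\mid\sigma]\le e^{\kappa n/2}$ by (4).

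Abel's identity says that the polynomials $A_N(y)=y(y+N)^{N-1}$ are of binomial type. In particular,
$$\sum_{N_1+\dots+N_K=m}\binom{m}{N_1,\dots,N_K}\prod_jA_{N_j}(w)=A_m(Kw).$$
Since $(1+N/w)^{N-1}=w^{-N}A_N(w)$ and $Kw=s$, it follows that
$$K^{-n}\sum_\tau\prod_{i,j}(1+N_{ij}/w)^{N_{ij}-1}=\prod_i(1+n_i/s)^{n_i-1}\le e^{\sum_in_i^2/s}.$$
Combine this with (6), conditional independence, (2) and Markov's inequality. We obtain that whp $\log M\le Cn\log\log K$ for a constant $C$.

**Step 3: removing the truncation.** Let $\Psi(\tau)=\sum_{\text{cells}}(W(S)-\widetilde W(S))$. Then $K^{-n}L(\tau)$ equals $e^{\Psi(\tau)}$ times the $\tau$-term of $M$. So the set $\{\tau:\Psi(\tau)\le\log Z-\log M-n\}$ has posterior probability at most $e^{-n}$. By Lemma 4 and Step 2, a posterior sample whp satisfies
$$\Psi(\tau)\ge\Lambda-o(n\log K).$$

There are at most $K/\delta$ large cells, so they contribute $\sum_{\text{large}}(W(S)-|S|\log K)+o(n\log K)$ to $\Psi$. The small cells contribute $\sum_{\text{small}}(W(S)-(|S|-1)\log K)^+$, which we now bound.

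In case (a), use Lemma 5 with parameter $1/4$, and take $\delta$ so small that $\Gamma\delta\le1/4$. Singletons contribute zero. For $N\ge2$ we have $(\Gamma x+1/4)N\le N-1$. So the small cells contribute at most $X=o_P(n\log K)$.

In case (b), $W(S)\le e(S)\log K$. By Lemma 6 with parameter $\varepsilon/2$, the small cells contribute at most $(\varepsilon n/2+X')\log K$, where $X'=o_P(n)$. ∎

The next lemma passes from posterior samples to arbitrary estimators.

**Lemma 8.** Let $C=C(\sigma,G)$ be any set of vertices, and let $U$ be defined by a posterior sample. Then
$$\operatorname{opt}\le\mathbb E|C|/n+\big(\delta+\mathbb E|U\setminus C|/n\big)^{1/2}.$$

*Proof.* Fix an estimator $\hat\sigma$. Let $A(\sigma)$ be the set on which $\sigma$ agrees with $\hat\sigma$ under an optimal permutation, with ties broken by a fixed rule. Put $B(\sigma)=A(\sigma)\setminus C(\sigma,G)$.

Given $(G,\hat\sigma)$, the truth $\sigma$ and the posterior sample $\tau$ are i.i.d. Hence
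$$\mathbb E|B(\sigma)\cap B(\tau)|=\sum_v\mathbb E\big[\mathbb P(v\in B(\sigma)\mid G,\hat\sigma)^2\big]\ge(\mathbb E|B(\sigma)|)^2/n.$$
The set $A(\sigma)\cap A(\tau)$ is covered by at most $K$ cells, one for each value of $\hat\sigma$. The small cells among these contain at most $\delta n$ vertices in total. So $|B(\sigma)\cap B(\tau)|\le\delta n+|U\setminus C|$. Finally, $|A(\sigma)|\le|C|+|B(\sigma)|$. ∎

## 5. Proof of Theorem 1(a)

We may assume $\Gamma\le2$. Indeed, the observer can resample each pair from $\mathrm{Ber}(r)$ with a chosen probability. This gives a block model with the same $r$ and no larger $Y$, and it reduces $\Gamma$ continuously to $0$.

Let $R=\sum_{\text{large}}|S|^2/s$. By (2), $R\le|U|+o_P(n)$. Proposition 7 and Lemma 5 give, whp,
$$\Gamma R-|U|\ge\Lambda/\log K-3\varepsilon n.\tag{7}$$

**Below the threshold.** Suppose $\limsup\Gamma<1$. Since $\Lambda\ge0$, (7) gives $(1-\Gamma)|U|\le4\varepsilon n$ whp. Apply Lemma 8 with $C=\emptyset$ and let $\varepsilon\to0$. This shows $\operatorname{opt}\to0$.

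**Above the threshold.** Suppose $\liminf\Gamma>1$. Lemma 3, (2) and Chebyshev's inequality give
$$\Lambda\ge\sum_iW(V_i)-n\log K=(\Gamma-1+o_P(1))\,n\log K.\tag{8}$$
Then (7) yields $(\Gamma-1)R\ge(\Gamma-1-5\varepsilon)n$ whp. As $\varepsilon$ is arbitrary,
$$\sum_{i,j}N_{ij}(1-N_{ij}/s)\le o_P(n).$$
The negative terms of this sum total $o_P(n)$, by (2). So all but $o_P(n)$ vertices lie in cells of size greater than $2s/3$.

By (2), applied to both $\sigma$ and $\tau$, all but $o_P(n)$ vertices lie in a $\sigma$-class and a $\tau$-class of size less than $4s/3$. Such a class contains at most one cell of size greater than $2s/3$. The cells satisfying all these size conditions therefore match distinct $\sigma$-labels to distinct $\tau$-labels. Hence $\operatorname{ov}(\sigma,\tau)\to1$ in probability. ∎

## 6. Proof of Theorem 1(b)

Deleting edges independently preserves $p/r$ and lowers $sp$ to any desired value. By (1), the case $sp\to\infty$ therefore follows from the case $a<\infty$, which we now assume.

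### 6.1 The large cells nearly solve a densest-subgraph problem

Put $t_0=1/\alpha\ge1$ and $\Phi(S)=e(S)-t_0|S|$. Consider any graph with balanced loads $b_v$, and a family $\mathcal S$ of disjoint vertex sets with union $U$. Define its *deficit* as
$$\Delta(\mathcal S)=\sum_v(b_v-t_0)^+-\sum_{S\in\mathcal S}\Phi(S).$$
Let $\operatorname{cut}(\mathcal S)$ count the edges joining distinct members of $\mathcal S$. Since $\sum_{v\in U}b_v\ge e(U)=\sum_Se(S)+\operatorname{cut}(\mathcal S)$, we have
$$\Delta(\mathcal S)\ge\sum_{v\notin U}(b_v-t_0)^++\sum_{v\in U}(t_0-b_v)^++\operatorname{cut}(\mathcal S)\ge0.\tag{9}$$
A level set $C_t=\{v:b_v>t\}$ receives no mass from edges that leave it. So $e(C_t)=\sum_{v\in C_t}b_v$, and in particular $\Phi(C_{t_0})=\sum_v(b_v-t_0)^+$.

Apply this to the disjoint union $H$ of the graphs $G[V_i]$. For large $n$ we have $Y=p/r$ and $p\le1/2$, so every monochromatic set satisfies
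$$e(S)\log Y-p|S|^2\le W(S)\le e(S)\log Y.\tag{10}$$
Both $p\sum_in_i^2$ and the number of edges of $H$ are $O_P(n)$. Using the sets $C_{t_0}\cap V_i$ in the definition of $\Lambda$ therefore gives
$$\Lambda\ge\alpha\log K\sum_v(b_v-t_0)^+-o_P(n\log K).$$
Proposition 7 and (10) now imply the following. For every $\varepsilon>0$ there is $\delta\in(0,\varepsilon)$ such that the family $\mathcal S$ of large cells of a posterior sample whp satisfies
$$\Delta(\mathcal S)\le\varepsilon n\quad\text{in }H.\tag{11}$$

### 6.2 The upper bound

Fix $t<t_0$. By (9) and (11), whp $|U\setminus C_t|\le\varepsilon n/(t_0-t)$. By (L2),
$$\limsup\mathbb E|C_t|/n\le\mu_a([t,\infty)).$$
For $a=0$, the same holds because almost all vertices of $H$ are isolated. Apply Lemma 8 with $C=C_t$, let $\varepsilon\to0$, and then let $t\uparrow t_0$. This gives $\limsup\operatorname{opt}\le\mu_a([t_0,\infty))$.

### 6.3 The lower bound

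Put $\beta=\mu_a((t_0,\infty))$ and $\varphi=\int(b-t_0)^+\,d\mu_a(b)$. We may assume $\beta>0$, so that $\varphi>0$. We first show that a family of small deficit cannot split the dense part of a community.

**Lemma 9.** For every $\eta>0$ there is $\xi>0$ such that the following holds whp in $F\sim G(m,p_m)$, where $mp_m\to a$. Every family of disjoint sets with deficit at most $\xi m$ has a member $S$ with $|S|\ge(\beta-\eta)m$ and $\Phi(S)\ge(\varphi-\eta)m$.

*Proof.* We use sprinkling. Fix a small $\nu\in(0,\beta/5)$. Choose $t\in(t_0,t_0+\nu)$ and then $a'\in(0,a)$ such that $\mu_{a'}((t,\infty))>\beta-\nu$. Write $F=F'\cup F''$ as a union of independent random graphs, with $F'\sim G(m,a'/m)$. The edge probability of $F''$ is at least $\zeta/m$, where $\zeta=(a-a')/2$.

Let $B$ be the set of vertices whose load in $F'$ exceeds $t$. Whp $|B|\ge(\beta-\nu)m$. The number of edges in a component of $F'[B]$ equals the sum of its loads. Since $t>1$, every component contains a cycle. As $F'$ has $O_P(1)$ cycles of each fixed length, $F'[B]$ has $o_P(m)$ components.

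A bipartition of $B$ is determined by its crossing $F'$-edges and by the side of one vertex in each component. So whp at most $\exp(O(\gamma\log(1/\gamma))m+o(m))$ bipartitions have at most $\gamma m$ crossing $F'$-edges.

Suppose both sides of a bipartition have at least $\nu m$ vertices, and $\gamma\le\zeta\nu^2/2$. Then it has at most $\gamma m$ crossing $F''$-edges with probability at most $e^{-\zeta\nu^2m/8}$. For small enough $\gamma>0$, a union bound shows that whp:

> $(*)$ Every bipartition of $B$ with both sides of size at least $\nu m$ is crossed by more than $\gamma m$ edges of $F$.

Now let $\mathcal S$ have union $U$ and deficit at most $\xi m$. By (L1), the vertices of $B$ have load greater than $t$ in $F$. So (9) gives $|B\setminus U|\le\xi m/(t-t_0)$ and $\operatorname{cut}(\mathcal S)\le\xi m$. Whp the squared degrees of $F$ sum to $O(m)$, so by Cauchy–Schwarz only $O(\sqrt\xi)\,m$ edges meet $B\setminus U$.

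Partition $B$ into $B\setminus U$ and the sets $S\cap B$ for $S\in\mathcal S$. For small $\xi$, fewer than $\gamma m$ edges join distinct parts, and $|B\setminus U|<\nu m$. If every part had size at most $|B|-\nu m$, we could group the parts into two sides of size at least $\nu m$, because $|B|\ge3\nu m$. That would contradict $(*)$. So some $S\in\mathcal S$ has $|S\cap B|\ge(\beta-2\nu)m$.

By (L2), whp at most $(\beta+\nu)m$ vertices of $F$ have load greater than $t$, and all loads are at most $\rho(a)+1$. At most $3\nu m$ of these vertices lie outside $S$. Therefore
$$\sum_{S'\in\mathcal S,\,S'\ne S}\Phi(S')\le\sum_{v\notin S}(b_v-t_0)^+\le\nu m+3(\rho(a)+1)\nu m.$$
Since $\sum_v(b_v-t_0)^+=(\varphi+o_P(1))m$, the lemma follows by taking $\nu$ and then $\xi$ small. ∎

Fix $0<\eta<\min(\beta,\varphi)/10$, take $\xi$ from Lemma 9, and let $\tau$ be a posterior sample. Call a class $V$ of $\sigma$ or of $\tau$ *typical* if:

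* $\big||V|/s-1\big|\le s^{-1/4}$;
* $G[V]$ satisfies the conclusion of Lemma 9;
* $\max_{S\subseteq V}\Phi(S)\le(\varphi+\eta)s$.

By Lemma 9, (L2) and (9), each $\sigma$-class is typical with probability $1-o(1)$. So the atypical $\sigma$-classes number $o_P(K)$ and contain $o_P(n)$ vertices. The same holds for $\tau$, because $(\tau,G)$ has the law of $(\sigma,G)$.

Apply (11) with $\varepsilon=\eta\xi/2$. The deficit is a sum of nonnegative deficits, one for each $\sigma$-class. At most $\eta K$ of these exceed $\xi s/2$. Hence at least $(1-\eta-o_P(1))K$ classes of $\sigma$ contain a cell $S$ with
$$|S|\ge(\beta-2\eta)s,\qquad\Phi(S)\ge(\varphi-2\eta)s.$$
Choose one such cell in each of these classes. Discard the $o_P(K)$ chosen cells that lie in atypical $\tau$-classes.

Two remaining cells cannot lie in the same $\tau$-class, since their union would have $\Phi\ge2(\varphi-2\eta)s>(\varphi+\eta)s$. So the remaining cells match distinct $\sigma$-labels to distinct $\tau$-labels. Therefore whp
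$$\operatorname{ov}(\sigma,\tau)\ge(1-2\eta)(\beta-2\eta).$$
Letting $\eta\to0$ completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

### 7.1 Reductions

Deleting edges independently lowers $d$ and preserves $\lambda$. So it suffices to treat $d=(1\pm\varepsilon)d_*$. By compactness, it then suffices to prove the claims for all large $K$ along any sequence $(K,\lambda_K)$ with $K\to\infty$ and $\hat\alpha\to\alpha$. The constant $c>0$ may depend on the sequence. For each $K$, asymptotic notation in probabilistic statements refers to $n\to\infty$.

Let $y=1+(K-1)\lambda\in[0,K]$. The function $h(y)/(y-1)^2$ is decreasing and at most $1$. Hence
$$(K-1)h(1-\lambda)\le\frac{(y-1)^2}{K-1}\le\frac{K-1}{h(K)}\,h(y).$$
So $d_{\rm up}\sim2K\log K/h(y)$ as $K\to\infty$, and
$$\Gamma_K:=\lim_{n\to\infty}\Gamma=\frac{d\,h(y)}{2K\log K}\longrightarrow(1\pm\varepsilon)g(\alpha).$$
If $\alpha>0$, then $h(y)\sim\alpha y\log K$, and so
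$$a_K:=sp=dy/K\longrightarrow a:=(1\pm\varepsilon)a_*(\alpha).$$

### 7.2 Above the threshold

Suppose $\liminf_n\operatorname{opt}$ tended to zero along a subsequence of $K$. Choosing a suitable large $n=n(K)$ for each such $K$ would contradict Theorem 1. This proves the recovery claim.

For detection, by Lemma 4 it suffices to show that $\Lambda>n$ whp when $K$ is large. If $\alpha=0$, this follows from (8), which also holds for fixed $K$.

If $\alpha>0$, fix $t\in(1/\alpha,\rho(a))$. By (L2) and the continuity of $\mu_a$, there is $c'>0$ such that, for all large $K$, whp $|C_t|\ge c'n$ in $H$. Since $e(C_t)\ge t|C_t|$, (10) gives, whp,
$$\Lambda\ge c'(\hat\alpha t-1)\,n\log K-(a_K+1)n>n.$$

### 7.3 Below the threshold: two sufficient conditions

Regard $z(\tau)$ as an $n\times n$ matrix, including its diagonal, and use the Frobenius inner product. Let $n_j'=|\tau^{-1}(j)|$. Direct expansion gives
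$$\langle z(\sigma),z(\tau)\rangle=K^2\sum_{i,j}\Big(N_{ij}-\frac{n_i}K-\frac{n'_j}K+w\Big)^2\le K^2\sum_{i,j}(N_{ij}-w)^2.\tag{12}$$
The inequality holds because centring the rows and columns of a matrix is an orthogonal projection.

We will prove that, under the block model,
$$Z=O_P(1)\qquad\text{and}\qquad\mathbb E\big\|\mathbb E[z(\sigma)\mid G]\big\|^2=o(n^2).\tag{13}$$
The first statement gives contiguity, because $\mathbb P(G\in\mathcal A)\le C\,\mathbb Q(\mathcal A)+\mathbb P(Z>C)$ for every $C$.

The second statement and Cauchy–Schwarz give $\mathbb E\langle z(\sigma),z(\hat\sigma)\rangle=o(n^2)$ for every estimator $\hat\sigma$. By (12), the table of $(\sigma,\hat\sigma)$ then satisfies $N_{ij}=n'_j/K+o_P(n)$. So $\operatorname{opt}\to1/K$.

### 7.4 Proof of (13) when $\alpha<1$

Choose $\gamma\in(\alpha,1)$ with $\gamma>1-\varepsilon$ if $\alpha=0$, and with $\gamma>\alpha\rho(a)$ if $\alpha>0$. The latter is possible by (L3). Let $\mathcal E$ be the event that $|n_i-s|\le n^{2/3}$ for all $i$ and
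$$W(S)\le\gamma|S|\log K+\sqrt n\quad\text{for all monochromatic }S.$$
For large $K$, the event $\mathcal E$ holds whp. This follows from Lemma 5 if $\alpha=0$, and from (10), (L1) and (L2) if $\alpha>0$.

Put $T=K/(Y\log^2K)$. For large $K$ we have $T\ge2$ and $Y\le K^\gamma$, and Lemma 3 gives $\kappa T\le1/2$. Let $t_{ij}=N_{ij}/w$. Call $(i,j)$ *heavy* if $t_{ij}>T$, and *light* otherwise.

Define $\widetilde L(\tau)$ from $L(\tau)$ by replacing the factor $e^{W(S)}$ of each heavy cell with $\min(e^{W(S)},K^{\gamma|S|})$. On $\mathcal E$ we have $L(\tau)\le e^{K^2\sqrt n}\widetilde L(\tau)$ for every $\tau$. Fix $\sigma$ with class sizes as in $\mathcal E$. We make three estimates.

**Heavy cells.** Consider a heavy cell of size $N$, with $t=N/w=Kx$. Let $\theta\ge0$ be minimal with $Y^\theta x\log^2K\ge1$. Heaviness gives $\theta\le1$. By (5), $\mathbb E[e^{\theta W}\mid\sigma]\le e^N$ for large $K$. Also $K^{-\gamma\theta}\le Y^{-\theta}\le x\log^2K$. Therefore
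$$\mathbb E[\min(e^W,K^{\gamma N})\mid\sigma]\le K^{\gamma(1-\theta)N}\,\mathbb E[e^{\theta W}\mid\sigma]\le\big(e\,t\,K^{\gamma-1}\log^2K\big)^N.\tag{14}$$

**All other pairs.** Subtract from (12) the contribution $(K-1)^2N_{ij}^2$ of each heavy cell, and drop the remaining diagonal terms, which are positive. A heavy cell satisfies $w\le N_{ij}\le2s$, so
$$K^2(N_{ij}-w)^2-(K-1)^2N_{ij}^2\le2KN_{ij}^2\le4nN_{ij}.$$
By (4), the product of the factors of all pairs not contained in a heavy cell has conditional mean at most
$$\exp\Big(\frac{\kappa w}2\sum_{\rm light}(t_{ij}-1)^2+2\kappa\sum_{\rm heavy}N_{ij}\Big)\le\exp\Big(\frac w2\sum_{\rm light}h(t_{ij})+\sum_{\rm heavy}N_{ij}\Big).\tag{15}$$
Here we used $(t-1)^2\le2Th(t)$ on $[0,T]$.

**Counting.** By the entropy bound on multinomial coefficients, the fraction of labellings $\tau$ with a given table $(N_{ij})$ is at most
$$\exp\Big(-\sum_{i,j}N_{ij}\log\frac{KN_{ij}}{n_i}\Big)=\exp\Big(-w\sum_{i,j}h(t_{ij})+o(n)\Big).\tag{16}$$

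Multiply (14), (15) and (16), and use $wh(t)\ge N\log t-N$ on the heavy cells. For large $K$, each table contributes at most
$$\exp\Big(-\frac w2\sum_{\rm light}h(t_{ij})-\sum_{\rm heavy}N_{ij}+o(n)\Big)$$
to $\mathbb E[Z\mathbf 1_{\mathcal E}\mid\sigma]$.

There are polynomially many tables. So for each $\eta>0$, the tables with $\max_{ij}|t_{ij}-1|>\eta$ whp contribute $e^{-\Omega(n)}$ to $Z$. On the other hand, $\mathbb P(Z\le e^{-\sqrt n})\le e^{-\sqrt n}$. Hence a posterior sample $\tau$ has $t_{ij}\to1$ in probability for all $i,j$. By (12),
$$\mathbb E\big\|\mathbb E[z(\sigma)\mid G]\big\|^2=\mathbb E\langle z(\sigma),z(\tau)\rangle=o(n^2).$$

It remains to bound the contribution to $Z$ of the tables with $\max_{ij}|t_{ij}-1|\le1/2$. These have no heavy cells, so (15) bounds $\mathbb E[L(\tau)\mid\sigma]$ without any condition on $\sigma$. By Stirling's formula, two independent uniform labellings produce such a table with probability
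$$O\big(n^{-(K^2-1)/2}\big)\,e^{-w\sum h(t_{ij})}.$$
Since $h(t)\ge(t-1)^2/3$ for $t\le3/2$, the expected contribution of these tables is at most
$$O\big(n^{-(K^2-1)/2}\big)\sum_{\sum N_{ij}=n}\exp\Big(-\sum_{i,j}\frac{(N_{ij}-w)^2}{6w}\Big)=O(1).$$
This proves (13).

### 7.5 Proof of (13) when $\alpha=1$

Here $a_K\to1-\varepsilon$ and $p>q$. We remove the noise as in [CMSW]. Put $p'=(p-q)/(1-q)\le p$. Then $G$ is the union of a block model with parameters $(p',0)$ and an independent $G(n,q)$. The same operation turns $G(n,p'/K)$ into $G(n,r)$. Both contiguity and the impossibility of recovery pass through this operation. So it suffices to prove (13) when $q=0$ and $\limsup sp<1$.

In that case each $G[V_i]$ is subcritical. The component $J$ of vertex $1$ has size $O_P(1)$, and whp it does not contain vertex $2$.

Given $G$ and the labels outside $J$, the common label of $J$ equals $j$ with probability proportional to $(1-p)^{|J||V_j\setminus J|}$. Since $|V_j\setminus J|=s+o_P(n)$ and $p=O(1/n)$, this law is uniform up to $o_P(1)$. So $\mathbb E[z_{12}(\sigma)\mid G]\to0$ in probability, which gives the second part of (13).

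Let $G$ have $m$ edges and $k$ components. By subcriticality, the cycle rank $m-n+k$ is $O_P(1)$, and whp $m\le n$. The likelihood $L(\tau)$ vanishes unless $\tau$ is constant on components. Every $\tau$ has at least $n^2/(2K)-n/2$ equally labelled pairs. Thus, when $m\le n$,
$$L(\tau)\le K^m(1-p)^{n^2/(2K)-3n/2}(1-p/K)^{-n^2/2}=O(K^m).$$
Hence $Z=O(K^{m-n+k})=O_P(1)$. This completes the proof of Theorem 2. ∎
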